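\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The thin-film equation in the critical dimension]{The thin-film equation with thermal noise\\ in the critical dimension}
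\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify continuum limits of the thin-film equation with space-time white thermal noise on a two-dimensional substrate, where the equation is quasilinear, degenerate and scaling-critical. For discretisations of mesh $1/N$ in detailed balance at temperature $T$, the limit is governed by $\theta=\lim\sqrt{2T/\pi}\,\log N$. If $0<\theta<1$, the noise disappears but leaves a precursor film behind: for data of bounded free energy the height converges, globally in time, to the unique solution of the thin-film equation with the obstacle $h\ge\theta$. This covers the no-slip mobility $h^3$. If the mobility is lifted by a polynomially small constant, the precursor film forms instantly from every initial condition, and for $\theta\ge1$, in particular at fixed temperature, the film flattens instantly. In the critical window at $\theta=1$ the equilibrium fluctuations converge to a conservative Liouville dynamics at the critical charge.
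\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the stochastic partial differential equation
\begin{equation}\label{tfe}\tag{TFE}
\partial_t h=-\nabla\cdot(M(h)\nabla\Delta h)+\sqrt{2T}\,\nabla\cdot(M^{1/2}(h)\xi),
\qquad h\ge0,\quad \int h=1,
\end{equation}
on the unit torus $\TT^d$. It was proposed in \cite{DMS05,GMR06} for the height $h$ of a viscous film at temperature $T$. Here $\xi$ is a vector-valued space-time white noise and $M$ is the mobility, with $M(h)=h^3$ under the no-slip condition. Set $\alpha=1-d/2$. The substitution $h(t,x)=\bar h+\ell^\alpha\hat h(t/\ell^4,x/\ell)$ reproduces \eqref{tfe} with mobility $M(\bar h+\ell^\alpha\hat h)$. Thus the nonlinearity weakens on small scales if $d=1$, whereas the physical dimension $d=2$ is critical.

For spatially coloured noise there is an existence theory, starting with \cite{FG18}; see \cite{MG21} for $d=2$. For singular noise, Gvalani and Tempelmayr \cite{GT23} constructed and estimated the renormalised model in the sense of regularity structures, for non-degenerate mobilities and subcritical regularity $\alpha>0$. Gess, Gvalani, Kunick and Otto \cite{GGKO23} introduced a discretisation of \eqref{tfe} in $d=1$ which satisfies detailed balance. Recently, Gess, Otto and Sauerbrey \cite{GOS26} constructed the one-dimensional dynamics by Dirichlet forms, and proved convergence of the discretisation when the mobility is non-degenerate and the constraint $h\ge0$ is dropped. None of these works covers white noise in $d=2$. As pointed out in \cite[Section 4.1]{GGKO23} and \cite[Section 1.3]{GOS26}, even the Gibbs measure is then unclear, since one would have to condition a two-dimensional free field to be non-negative.

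We treat $d=2$ by passing to the limit in discretisations of the kind proposed in \cite{GGKO23}, keeping both the constraint and the degeneracy of $M$. With mesh size $1/N$ and temperature $T=T_N$, the relevant parameter is
\begin{equation}\label{theta}
\theta_N:=\sqrt{2T_N/\pi}\,\log N ,
\end{equation}
the depth of the deepest thermal dent in an unconstrained film. Suppose that $\theta_N\to\theta\in(0,1)$. Then the variance of the height at a point is of order $1/\log N$, and one might expect the deterministic thin-film equation in the limit. Our main result, Theorem~\ref{thm:main}, shows that the limit is instead the obstacle problem
\begin{equation}\label{obstacle}
\partial_th=\nabla\cdot(M(h)\nabla p),\qquad p=-\Delta h-\Pi,\qquad
h\ge\theta,\quad\Pi\ge0,\quad (h-\theta)\Pi=0 .
\end{equation}
The film touches the substrate on a vanishing fraction of the sites, and these contacts hold it at the macroscopic distance $\theta$. Precursor films are commonly put in by hand to avoid the singularity of a moving no-slip contact line \cite{HS71}. Here one is produced by the noise, with a thickness that does not depend on the mobility.

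Two further theorems describe what happens when the precursor film uses up all the mass. For $\theta\ge1$ the limit is trivial (Theorem~\ref{thm:flat}); this includes every fixed temperature. In a window around $\theta=1$ the equilibrium fluctuations have a non-Gaussian limit, in which the disjoining pressure $\Pi$ is a critical Gaussian multiplicative chaos (Theorem~\ref{thm:crit}).

\subsection{Comparison to earlier work}
That a wall repels a two-dimensional interface through an effective exponential potential is a classical prediction \cite{BHL83}. For the lattice free field, entropic repulsion was quantified by Bolthausen, Deuschel and Giacomin \cite{BDG01}, whose asymptotics of the maximum give the constant in \eqref{theta}. The static part of Theorem~\ref{thm:crit} is a short consequence of the work of Biskup, Gufler and Louidor \cite{BGL24}; our concern is the dynamics.

Scaling limits of interface dynamics with \emph{constant} mobility are known with a conservation law \cite{Nis02}, with a wall \cite{Fun03}, and with both in $d=1$ \cite{Zam08}. In the last two works the obstacle in the limit is the wall itself. Logarithmic tuning of the coupling is familiar from semilinear critical equations \cite{CSZ23,CET23}. Non-conservative Liouville dynamics below the critical charge were constructed in \cite{Gar20,HKK23}.

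We pass to the limit in a gradient flow structure, in the spirit of \cite{SS04,Fat16}, using the convexity inequality behind the HWI inequality of Otto and Villani \cite{OV00}. The proof of Theorem~\ref{thm:crit} adapts the stability argument of Ambrosio, Savar\'e and Zambotti \cite{ASZ09} to a degenerate, state-dependent metric. For uniqueness in \eqref{obstacle} we use a solution-dependent $H^{-1}$-norm, as Barrett and Blowey \cite{BB99} and Conti, Galimberti, Gatti and Giorgini \cite{CGGG24} did for Cahn--Hilliard equations with bounded mobility. That estimate is critical and our mobility is unbounded, so we need a weighted version of it.

\subsection{Outline of the paper}
Section~\ref{sec:setup} introduces the dynamics and states the results. Theorems~\ref{thm:main} and~\ref{thm:flat} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:crit} in Section~\ref{sec:crit}. Appendix~\ref{app} contains the deterministic uniqueness proof.

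\section{Set up and main results}\label{sec:setup}

\subsection{The discrete dynamics}
Let $\Lambda=(N^{-1}\mathbb Z/\mathbb Z)^2$. We identify functions on $\Lambda$ with piecewise constant functions on $\TT^2$, which defines $\int$, $\la\cdot,\cdot\ra$ and $\|\cdot\|_q$. On lattice functions, $\nabla$ is the forward difference quotient, $-\nabla\cdot$ is its adjoint, and $\Delta=\nabla\cdot\nabla$. Distances between sites are counted in lattice steps. The energy is $E(h)=\frac12\|\nabla h\|_2^2$; on the lattice this is $\frac12\sum(h_x-h_y)^2$, summed over edges.

Let $\phi$ be the mean-free lattice free field, with density proportional to $e^{-E}$. It satisfies $\operatorname{Var}\phi_x=\frac1{2\pi}\log N+O(1)$. We write $\mu$ for the law of $1+\sqrt T\phi$, and define the Gibbs measure by
\[
\nu:=\mu(\,\cdot\,|\,\Omega),\qquad \Omega:=\Big\{h:\Lambda\to[0,\infty)\ \Big|\ \int h=1\Big\}.
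\]

\begin{assumption}\label{ass}
There is $m\ge0$ such that the following holds.
\begin{enumerate}
\item[(i)] $M\in C^2((0,\infty))$, and on each interval $[\delta,\infty)$ with $\delta>0$ we have $c_\delta r^m\le M(r)\le C_\delta r^m$ and $|M'|+|M''|\le C_\delta M$.
\item[(ii)] The mobility of an edge $\{x,y\}$ is $M_N(h_x,h_y)=\mathsf M(h_x,h_y)+\varepsilon_N$, where $0\le\varepsilon_N\to0$. The function $\mathsf M$ is continuous and symmetric on $(0,\infty)^2$, $\mathsf M(r,r)=M(r)$, and
\[
c\,(a\wedge1)^2(b\wedge1)^m\le\mathsf M(a,b)\le C(1+b)^m\qquad\text{for }a\le b .
\]
\end{enumerate}
We call the mobility \emph{lifted} if $\varepsilon_N\ge N^{-\kappa}$ for some $\kappa\in(0,1)$.
\end{assumption}

Examples for $M(r)=r^m$ are $\mathsf M(a,b)=M(\frac{a+b}2)$ with any $m\ge0$, and the mobility $\mathsf M(a,b)=(b-a)/\int_a^bM^{-1}$ of \cite{GR00,GGKO23} with $m\le3$. Assumption~\ref{ass} and the bound $\sup_NT_N<\infty$ are in force throughout.

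We regard the edge mobilities as a diagonal matrix field $M_N=M_N(h)$. For a function $F$ on $\Omega$, let $DF$ be its mean-free gradient with respect to $\la\cdot,\cdot\ra$. The form
\begin{equation}\label{form}
\cE_N(F):=T\int\la\nabla DF,M_N\nabla DF\ra\,d\nu,\qquad F\in C^1(\Omega),
\end{equation}
has bounded coefficients and is locally uniformly elliptic in the interior of the simplex $\Omega$. Its closure therefore defines a conservative $\nu$-reversible diffusion $(h^N_t)_{t\ge0}$ for every initial law $\rho_0\ll\nu$; see \cite{FOT11}. If the mobility is lifted, then by Nash--Moser theory the diffusion has a continuous, strictly positive transition density on $\Omega\times\Omega$, and every initial law is allowed.

For smooth $\mathsf M$, the diffusion solves in the interior of $\Omega$ the It\^o equation
\[
dh=-\nabla\cdot(M_N\nabla\Delta h)\,dt+\sqrt{2T}\,\nabla\cdot(M_N^{1/2}dW)+Tb_N(h)\,dt .
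\]
Here $dW$ is lattice white noise and $b_N$ is the correction required by detailed balance, as in \cite{GGKO23}. It vanishes if $\mathsf M(a,b)$ depends only on $a+b$.

\subsection{The macroscopic limit}
For $\theta\in(0,1)$ let $\K:=\{v\in H^1(\TT^2)\mid v\ge\theta,\ \int v=1\}$.

\begin{definition}\label{def}
A solution of \eqref{obstacle} on $[0,\tau]$ is a $\K$-valued $h\in C([0,\tau];L^2)$, together with a mean-free $p\in L^2(0,\tau;H^1)$, such that
\begin{equation}\label{class}
\sup_tE(h_t)+\int_0^\tau\!\!\int M(h)|\nabla p|^2<\infty,
\end{equation}
$\partial_th=\nabla\cdot(M(h)\nabla p)$ in the sense of distributions, and for almost every $t$
\begin{equation}\label{VI}
E(v)\ge E(h_t)+\la p_t,v-h_t\ra\qquad\text{for all }v\in\K .
\end{equation}
\end{definition}

The free energy of a probability measure $\rho$ on $\Omega$ is $\F(\rho):=T\Ent(\rho|\mu)$, where $\Ent$ denotes relative entropy. Let $\rho^N_t$ be the law of $h^N_t$.

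\begin{theorem}[Precursor film]\label{thm:main}
Let $\theta_N\to\theta\in(0,1)$. For every $h_0\in\K$, problem \eqref{obstacle} has a unique global solution $\cS_th_0$ with initial value $h_0$. Moreover, the following holds.
\begin{enumerate}
\item[(i)] Suppose that $\sup_N\F(\rho_0^N)<\infty$ and that $h^N_0\to h_0$ in law in $L^2(\TT^2)$. Then $h_0\in\K$ almost surely, and the finite-dimensional distributions of the $L^2$-valued process $(h^N_t)_{t\ge0}$ converge to those of $(\cS_th_0)_{t\ge0}$. Every $h_0\in\K$ is the limit of such initial data.
\item[(ii)] Suppose that the mobility is lifted, and let the initial laws be arbitrary. Then every subsequence has a further subsequence along which the finite-dimensional distributions of $(h^N_t)_{t>0}$ converge. The limit $(h_t)_{t>0}$ is $\K$-valued, and for $0<s<t$
\[
h_t=\cS_{t-s}h_s\quad\text{almost surely},\qquad \E E(h_t)\le Ct^{-2},
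\]
with $C$ independent of the initial laws.
\end{enumerate}
\end{theorem}

\begin{theorem}[Triviality]\label{thm:flat}
Let $\liminf\theta_N\ge1$ and let the mobility be lifted. Then, for arbitrary initial laws, every $t>0$ and every $\varphi\in C(\TT^2)$, we have $\la\varphi,h^N_t\ra\to\int\varphi$ in probability.
\end{theorem}

\begin{remark}[Interpretation]
Part (i) allows $\varepsilon_N=0$. Its basic example is a smooth profile $h_0>\theta$ carrying its thermal roughness, that is, $h_0+\sqrt T\phi$ conditioned to be positive. Part (ii) shows that the precursor film is not an artefact of such data, since it also appears on an initially dry substrate. The two parts together give $E(\cS_th_0)\le Ct^{-2}$. Hence the area of $\{\cS_th_0=\theta\}$ tends to zero: every droplet spreads, also without slip.

The obstacle does change the evolution. If $h_0$ is smooth and equals $\theta+|x|^4$ near the origin, then the classical solution of the thin-film equation immediately drops below $\theta$.

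For $M(r)=r^m$, normalising the mean height $\bar h$ to one replaces $T$ by $T/\bar h^2$ and changes the unit of time. Theorem~\ref{thm:main} thus also describes films of thickness of order $\log N$ at fixed temperature.
\end{remark}

\subsection{The critical window}
Let $\mu_\infty$ be the law of the mean-free continuum free field $\Phi$ on $\dot H^{-1}(\TT^2)$, and let $\Phi_r$ denote its circle averages. Put
\[
\gamma:=\sqrt{8\pi},\qquad
\cZ_\Phi(dx):=\lim_{r\to0}\sqrt{\log(1/r)}\;r^2e^{-\gamma\Phi_r(x)}dx,\qquad
\mathfrak m_N:=\frac{2\log N-\frac34\log\log N}{\sqrt{2\pi}} .
\]
The finite measure $\cZ_\Phi$ is the critical Gaussian multiplicative chaos. The limit exists in probability; see \cite[Section 2]{BGL24} and the proof of Lemma~\ref{lem:gibbs}. For $\lambda\ge0$ let $\nu_\lambda$ be the probability measure proportional to $\exp(-\lambda\cZ_\Phi(\TT^2))\mu_\infty$, and let
\[
\cE_\lambda(F):=\int\|\nabla DF\|_2^2\,d\nu_\lambda
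\]
on cylinder functions. By these we mean smooth functions of finitely many Fourier coefficients that are bounded together with their derivatives.

\begin{theorem}[Critical fluctuations]\label{thm:crit}
There is a universal constant $c_*>0$ with the following property. Let $M(1)=1$ and $T_N^{-1/2}-\mathfrak m_N\to s\in(-\infty,\infty]$, and put $\lambda=c_*e^{-\gamma s}$. If $h^N_0$ has law $\nu$, then $(h^N-1)/\sqrt{T_N}$ converges in law in $C([0,\infty);H^{-3}(\TT^2))$ to the stationary diffusion associated with the closure of $\cE_\lambda$. This diffusion is a martingale solution of
\begin{equation}\label{liouville}
\partial_t\Phi=-\Delta\big(\Delta\Phi+\gamma\lambda\cZ_\Phi\big)+\sqrt2\,\nabla\cdot\xi .
\end{equation}
\end{theorem}

No lift is needed here. If $\limsup\theta_N<1$, then $\lambda=0$ and \eqref{liouville} is linear.

\begin{remark}[What is not proved]
In Theorem~\ref{thm:main}~(ii) we do not identify the outcome of the initial layer in terms of the data. We do not know whether the lift can be removed there or in Theorem~\ref{thm:flat}. We do not treat $\theta=0$ out of equilibrium, nor counterterms that alter the Gibbs measure.
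\end{remark}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:flat}}\label{sec:proof}

Constants $c,C$ do not depend on $N$, and all estimates are meant for large $N$. In this section $\theta_N\to\theta\in(0,\infty]$; for Theorem~\ref{thm:flat} this holds after passing to a subsequence. We set
\[
\F_*:=\F(\nu)=-T\log\mu(\Omega),\qquad\text{so that}\qquad \F(\rho)-\F_*=T\Ent(\rho|\nu).
\]
For $a>0$ the Gaussian tail bound gives
\begin{equation}\label{tail}
\mathbb P(\sqrt T\phi_x\le-a)\le N^{-(2-o(1))a^2/\theta_N^2}.
\end{equation}
In particular $\mu(\Omega)\to1$ and $\F_*\to0$ if $\theta<1$.

\subsection{Strategy of the proof}
We never compute the force exerted by the substrate. We work with the total pressure, which is controlled by the dissipation, and identify it through a convexity inequality that turns into \eqref{VI}. The obstacle enters through the limit of $\F$. The difficulty is that the mobility degenerates exactly where the substrate acts, so that the dissipation does not see the pressure there. We show that such sites are few (Lemma~\ref{lem:low}) and, for most times, not too thin (Lemma~\ref{lem:dry}). The same convexity inequality, combined with conservation of mass, brings the free energy down from infinity. We first collect the standard tools.

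\subsubsection{Pressure and dissipation}
Call $\rho=f\nu$ \emph{regular} if $f$ lies in the domain of $\cE_N$ and is bounded above and below by positive constants, which may depend on $N$. Its pressure and dissipation are
\[
p:=TD\log f,\qquad\D(\rho):=\E_\rho\la\nabla p,M_N\nabla p\ra .
\]
If the density of $\rho_0$ is bounded above and below, then $\rho_t$ is regular for $t>0$, with the same bounds. If the mobility is lifted, $\rho_t$ is regular for $t>0$ whatever $\rho_0$ is. In both cases, for $F\in C^1(\Omega)$,
\begin{equation}\label{flow}
\frac d{dt}\F(\rho_t)=-\D(\rho_t),\qquad
\frac d{dt}\E_{\rho_t}F=-\E_{\rho_t}\la M_N\nabla p_t,\nabla DF\ra .
\end{equation}
For any initial law, $\F(\rho_t)$ is non-increasing by Jensen's inequality.

\subsubsection{Convexity}
Let $A\subset\Omega$ be closed and convex with non-empty interior. Let $\rho=f1_A\nu$ be a probability measure, with $f\in W^{1,2}(A)$ bounded above and below, and let $\rho'$ be a probability measure on $A$. Let $S$ be the optimal transport map from $\rho$ to $\rho'$ for any Euclidean norm. Then, with $p=TD\log f$,
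\begin{equation}\label{tangent}
\F(\rho')\ge\F(\rho)+\E_\rho\big[\la p,S(h)-h\ra+E(S(h)-h)\big].
\end{equation}
This is the subdifferential inequality for the entropy relative to Lebesgue measure on $A$ \cite[Theorem 10.4.9]{AGS08}, added to the Taylor expansion of the quadratic function $E$. We also use Talagrand's inequality \cite{OV00}: for $\varpi\in\{\mu,\nu\}$ and any $\rho$ there is a coupling $(h,h')$ of $\rho$ and $\varpi$ with
\begin{equation}\label{talagrand}
\E E(h-h')\le T\Ent(\rho|\varpi).
\end{equation}

\subsubsection{Sobolev inequalities}
Uniformly in $N$, mean-free lattice functions satisfy
\begin{equation}\label{sob}
\|u\|_2\le C\|\nabla u\|_1,\qquad\|u\|_2^2\le C\|u\|_1\|\nabla u\|_2,\qquad\|u\|_q\le C_q\|\nabla u\|_2\quad(q<\infty).
\end{equation}
Effective resistances in a box $B$ of $L\times L$ sites are at most $C\log L$, that is,
\begin{equation}\label{osc}
(\operatorname{osc}_Bu)^2\le C\log L\sum_{\text{edges }\{x,y\}\subset B}(u_x-u_y)^2 .
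\end{equation}

\subsection{Static estimates}
Let $n_\delta(h)$ be the number of sites with $h_x\le\delta$.

\begin{lemma}[Low sites]\label{lem:low}
For every $\sigma\in(0,1)$ there is $\delta>0$ such that $\E_\rho n_\delta\le N^\sigma(1+\F(\rho))$ for all $\rho$ on $\Omega$. For $\delta=(\log N)^{-3}$ we have $\E_\rho n_\delta\le C(\log N)^2(1+\F(\rho))$.
\end{lemma}

\begin{proof}
Let $2\le L\le N/20$. Subtract from the function $\log_+(L/(1+|x|))$, where $|x|$ is the supremum distance to the origin, its translate by $2L$ steps. Normalise the result to obtain a mean-free $g$ with $\|\nabla g\|_2=1$. It is supported in $\{|x|\le3L\}$ and $g(0)\ge c\sqrt{\log L}$.

Let $\Gamma$ be a set of sites with mutual distances larger than $7L$. The translates $g(\cdot-x)$, $x\in\Gamma$, are orthonormal in the Cameron--Martin space of $\phi$. Condition on the component of $\phi$ orthogonal to them. Then, under $\mu$,
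\begin{equation}\label{indep}
(h_x)_{x\in\Gamma}\text{ are independent Gaussians with standard deviation }\sqrt Tg(0).
\end{equation}
Let $a_x$ and $q_x$ be the conditional probabilities of $h_x\le\delta$ and of $h_x<0$. With $\Psi$ the standard Gaussian tail function and $r:=\delta/(\sqrt Tg(0))$, we have $a_x=\Psi(z)$ and $q_x=\Psi(z+r)$ for some $z$. If $z\ge2\sqrt{\log N}$, then $a_x\le N^{-2}$. Otherwise we use $-(\log\Psi)'(z)\le z_++1$. In both cases
\[
a_x\le N^{-2}+Rq_x,\qquad R:=\exp\big(r(r+1+2\sqrt{\log N})\big).
\]
Put $\beta=\log(1+1/R)\ge1/(2R)$. The conditional expectation of $1_{h_x\ge0}\exp(\beta1_{h_x\le\delta})$ is at most $1-q_x+a_x/R\le1+N^{-2}$. Hence
\[
\int_\Omega\exp\big(\beta\,\#\{x\in\Gamma\mid h_x\le\delta\}\big)\,d\mu\le e .
\]
Since $\rho$ is carried by $\Omega$, the entropy inequality bounds the $\rho$-expectation of this cardinality by $2R(1+\Ent(\rho|\mu))$. The lattice can be partitioned into $CL^2$ sets $\Gamma$, and $1/T\le C(\log N)^2$. Therefore
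\[
\E_\rho n_\delta\le CL^2R(\log N)^2(1+\F(\rho)),\qquad r\le C\delta\log N/\sqrt{\log L}.
\]
For the first claim take $L=\lfloor N^{\sigma/4}\rfloor$ and $\delta$ so small that $R\le N^{\sigma/4}$. For the second take $L=2$.
\end{proof}

We record the resulting control of the pressure. Let $\rho$ be regular, and let $M_N\ge cN^{-\kappa}$ on an event $A$, with $\kappa\in(0,1)$. Edges with both endpoints above $\delta$ have mobility bounded below. So Lemma~\ref{lem:low} with $\sigma=1-\kappa$ gives
\begin{equation}\label{inv}
\E_\rho1_A\|M_N^{-1}\|_2^2\le C\min\{N^{2\kappa},\,1+N^{\kappa-1}\F(\rho)\}.
\end{equation}
Moreover $\|\nabla p\|_1^2\le C\la\nabla p,M_N\nabla p\ra\|M_N^{-1}\|_2$. By \eqref{sob} and H\"older's inequality,
\begin{equation}\label{press}
\E_\rho1_A\|p\|_2^{4/3}\le C\D(\rho)^{2/3}\big(\E_\rho1_A\|M_N^{-1}\|_2^2\big)^{1/3}.
\end{equation}

\begin{lemma}[Entropic repulsion]\label{lem:rep}
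Let $\rho^N$ be probability measures on $\Omega$ such that $\F(\rho^N)-\F_*$ is both $O(1+\F_*)$ and $o(N^2)$. Then, for continuous $\varphi\ge0$ and $\eta>0$,
\[
\rho^N\Big(\la\varphi,h\ra\le(\theta\wedge1)\int\varphi-\eta\Big)\to0 .
\]
\end{lemma}

\begin{proof}
Since $\Ent(\rho(\cdot|A)|\nu)\le(\Ent(\rho|\nu)+\log2)/\rho(A)$, the hypotheses survive conditioning on events whose probability is bounded below. It therefore suffices to prove
\[
\liminf\E_{\rho^N}\la\varphi,h\ra\ge(\theta\wedge1)\int\varphi,
\]
and we may assume that $T$ converges.

Let $B$ be a box of side $L=o(N)$. Let $Y_B(h)$ be the average of $h$ over $B$ minus its minimum over $B$, and put $Y(h)=N^{-2}\sum_x\varphi_xY_{x+B}(h)$, where $\varphi_x$ are the cell averages of $\varphi$. On $\Omega$ the minima are non-negative, so $Y(h)\le\la\varphi,h\ra+o(1)$ uniformly. Each edge lies in at most $L^2$ translates of $B$. Thus \eqref{osc} and the Cauchy--Schwarz inequality give
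\[
|Y(h)-Y(h')|\le C\frac LN\sqrt{\log L}\,\|\nabla(h-h')\|_2 .
\]
By \eqref{talagrand} and translation invariance, for $\varpi\in\{\mu,\nu\}$,
\begin{equation}\label{key}
\E_{\rho^N}\la\varphi,h\ra\ge\E_\varpi Y_B\int\varphi-C\frac LN\sqrt{\log L}\sqrt{T\Ent(\rho^N|\varpi)}-o(1).
\end{equation}
The maximum of the Dirichlet free field in a box of side $L$, divided by $\log L$, converges in probability to $\sqrt{2/\pi}$ \cite[Theorem 2]{BDG01}. By the Markov property and Jensen's inequality it follows that
\begin{equation}\label{max}
\E_\mu Y_B\ge(1-o(1))\sqrt{2T/\pi}\,\log L\qquad\text{as }L\to\infty .
\end{equation}

\textbf{Case 1} ($\theta<1$)\textbf{.} Here $\F(\rho^N)$ is bounded. Take $\varpi=\mu$ and $L=\lfloor N/\log N\rfloor$ in \eqref{key} and \eqref{max}.

\textbf{Case 2} ($\theta\ge1$ and $T\to0$)\textbf{.} Let $L_*=\exp\sqrt{\pi/(2T)}=N^{1/\theta_N}$, which tends to infinity. Fix a small $\sigma>0$ and put $L_1=L_*^{1-\sigma}\le N$. We first bound $\F_*$. Reweight the law of $\phi$ by the factor $\exp(-\frac12L_1^{-2}\sum_x\phi_x^2)\le1$. In Fourier variables, the expectation of this factor is at least
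\[
\prod_{0<|k|\le N}\Big(1+\frac{CN^2}{L_1^2|k|^2}\Big)^{-1/2}\ge\exp\big(-C(N/L_1)^2\log L_1\big).
\]
The reweighted field has variance at most $\frac1{2\pi}\log L_1+C$, so each event $|\sqrt T\phi_x|>1$ has probability at most $2L_1^{-2}$. By \v Sid\'ak's inequality, none of them occurs with probability at least $\exp(-C(N/L_1)^2)$. Hence $\F_*\le C(N/L_1)^2\log L_1$.

Now take $\varpi=\mu$ and $L=\lfloor L_*^{1-2\sigma}\rfloor$. The error in \eqref{key} is at most $C(L/L_1)\log L_1+o(1)\to0$, and the right-hand side of \eqref{max} tends to $1-2\sigma$. Let $\sigma\to0$.

\textbf{Case 3} ($\lim T>0$)\textbf{.} Take $\varpi=\nu$ and $L$ fixed, so that the error in \eqref{key} vanishes. As $\E_\nu Y_B=1-\E_\nu\min_Bh$, we have to show that $\E_\nu\min_Bh\to0$ as $L\to\infty$, uniformly in large $N$.

Choose $k\ge cL^2$ edges in $B$ at mutual distance at least $3$. Condition on the sums $h_x+h_y$ along these edges and on all other heights. The edges then become independent. Call one of them good if its sum and its six neighbouring heights are at most $a$. Since $\E_\nu h_x=1$, at least half of them are good with probability at least $1-C/a$. On a good edge, the conditional probability of $h_x\le\eta$ is at least some $c(a,\eta)>0$. Thus
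\[
\nu(\min\nolimits_Bh>\eta)\le C/a+(1-c(a,\eta))^{k/2}.
\]
Finally, $h_x$ is non-negative with a log-concave law of mean one, so $\E_\nu h_x^2\le C$. This upgrades convergence in probability to convergence of the expectation.
\end{proof}

\subsection{Coming down from infinity}

\begin{proposition}[Uniform bound on the free energy]\label{prop:down}
Let the mobility be lifted. For $t>0$, $N\ge N_0(t)$ and every initial law,
\[
\F(\rho^N_t)-\F_*\le\min\{CN^{2\kappa}t^{-2},\ \F_*+Ct^{-2}\}.
\]
\end{proposition}

\begin{proof}
Write $\cG=\F(\rho_t)-\F_*$ and $\D=\D(\rho_t)$. Apply \eqref{tangent} with $A=\Omega$, $\rho=\rho_t$ and $\rho'=\nu$, and put $u=h-S(h)$. Both $h$ and $S(h)$ lie in $\Omega$, so $\|u\|_1\le2$. By \eqref{sob} and Young's inequality,
\[
\cG+\E E(u)\le\E\la p,u\ra\le C\E\|p\|_2\|\nabla u\|_2^{1/2}\le\E E(u)+C\E\|p\|_2^{4/3}.
\]
Together with \eqref{inv} and \eqref{press} this gives
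\[
\cG^3\le C\D^2\min\{N^{2\kappa},\,1+N^{\kappa-1}(\cG+\F_*)\}.
\]
Since $\cG'=-\D$, the first entry yields $\cG'\le-cN^{-\kappa}\cG^{3/2}$, hence the first bound. In particular $\cG(t/3)\le N^2$ for $N\ge N_0(t)$. As long as $\cG\ge\F_*$, the second entry yields
\[
\cG'\le-c\min\{\cG^{3/2},\,N^{(1-\kappa)/2}\cG\}.
\]
So $\cG$ falls below $\max\{\F_*,N^{1-\kappa}\}$ within a further time $CN^{(\kappa-1)/2}\log N\le t/3$. From then on $\cG'\le-c\,\cG^{3/2}$ until $\cG\le\F_*$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
By Proposition~\ref{prop:down}, Lemma~\ref{lem:rep} applies to $\rho^N_t$. Use it for the two functions $\|\varphi\|_\infty\pm\varphi$ and recall that $\int h=1$.
\end{proof}

\subsection{The limit of the free energy}
For the rest of this section $\theta\in(0,1)$. We fix
\begin{equation}\label{good}
\varsigma:=\frac1{2m+4},\qquad\Omega':=\{h\in\Omega\mid\min h\ge N^{-\varsigma}\}.
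\end{equation}
The set $\Omega'$ is convex, and $M_N\ge cN^{-1/2}$ on it. Convergence of measures means weak convergence on $L^2(\TT^2)$.

\begin{lemma}[$\Gamma$-convergence]\label{lem:gamma}
\emph{(i)} If $\F(\rho^N)$ is bounded, then $(\rho^N)$ is tight. If also $\rho^N\to\rho$, then $\rho(\K)=1$ and $\E_\rho E\le\liminf\F(\rho^N)$.

\emph{(ii)} For every $v\in\K$ there are probability measures $\sigma^N$ on $\Omega'$ with $\F(\sigma^N)\to E(v)$ and $\E_{\sigma^N}\|h-v\|_2^4\to0$.
\end{lemma}

\begin{proof}
(i) By \eqref{talagrand} we can write $h=1+\sqrt T\phi+u$ with $\E E(u)\le\F(\rho^N)$. Here $\E\|\sqrt T\phi\|_2^2\le CT\log N\to0$. The lattice energies are equicoercive in $L^2$ and satisfy the lower limit inequality with respect to the continuum energy. This gives tightness and the lower bound. The constraint $h\ge\theta$ follows from Lemma~\ref{lem:rep}.

(ii) Since $\theta<1$, smooth functions with $\min v>\theta$ are $H^1$-dense in $\K$, and by a diagonal argument we may assume that $v$ is one of them. Let $v_N$ be its cell averages. By \eqref{tail}, $v_N+\sqrt T\phi$ lies in $\Omega'$ with probability tending to one. Let $\sigma^N$ be its law conditioned on this event. The Cameron--Martin formula gives $\F(\sigma^N)=E(v_N)+O(\sqrt T)$, and $\E\|\sqrt T\phi\|_2^4\to0$.
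\end{proof}

\subsection{Absence of dry sites}
A bound on the free energy allows events of probability $\exp(-C(\log N)^2)$, and so does not exclude extremely thin sites. The dissipation does.

\begin{lemma}[No dry sites]\label{lem:dry}
Fix $K$. Uniformly over regular $\rho=f\nu$ with $f\le e^{K/T}$, we have $\rho(\Omega\setminus\Omega')\le o(1)(1+\D(\rho))$.
\end{lemma}

\begin{proof}
Put $\ell=\log N$ and $\delta=\ell^{-3}$. We have $\F(\rho)\le K+1$ and $\rho\le e^{C\ell^2}\mu$. By \eqref{tail},
\[
\rho(\max h>\ell)\le\exp(C\ell^2-c\ell^3)\to0 .
\]
For an ordered pair $(x,y)$ of neighbours let $s=h_x+h_y$ and $b=\min\{s/2,\delta\}$. Call the pair \emph{steep} if $s\ge N^{-\varsigma}$ and $h_x\le\delta b$.

\textbf{Step 1.} We show that steep pairs are unlikely. Let $\partial_{xy}$ be the derivative in the direction $1_x-1_y$. Then
\[
\D(\rho)=4T^2N^4\sum_{\text{edges}}\int M_N(h_x,h_y)(\partial_{xy}\sqrt f)^2\,d\nu .
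\]
Consider a line in this direction on which $N^{-\varsigma}\le s\le2\ell$ and all other heights are at most $\ell$. Parametrise it by $r=h_x$. For $r\in(0,b]$ we have $M_N(h_x,h_y)\ge cN^{-1/2}r^2$. On the same interval $E/T$ varies by at most $C\ell\delta/T\le C$, so the density of $\nu$ is comparable to a constant.

Hardy's inequality reads $\int_0^{b'}(g-g(b'))^2\le4\int_0^{b'}r^2(g')^2$. Averaging over $b'\in[b/2,b]$ gives
\[
\int_0^{\delta b}g^2\le C\delta\int_0^bg^2+C\int_0^br^2(g')^2 .
\]
Apply this to $g=\sqrt f$, integrate over the lines and sum over the pairs. By Lemma~\ref{lem:low},
\[
\rho(\text{some pair is steep},\ \max h\le\ell)\le C\delta\,\E_\rho n_\delta+CN^{-7/2}T^{-2}\D(\rho)\le o(1)(1+\D(\rho)).
\]

\textbf{Step 2.} Suppose that no pair is steep. If $h_x\le\delta^2$, then every neighbour $y$ satisfies $h_y\le\max\{N^{-\varsigma},2h_x/\delta\}$. By iteration, $h_x<N^{-\varsigma}$ forces $h\le N^{-\varsigma/2}$ at all sites within distance $R=c\ell/\log\ell$ of $x$. Apply \eqref{indep} with $L=2$ to a set of $cR^2$ of these sites, and sum over $x$. The $\rho$-probability of such a patch is at most
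\[
N^2e^{C\ell^2}\big(CN^{-\varsigma/2}T^{-1/2}\big)^{cR^2}\le\exp\big(C\ell^2-c\ell^3/(\log\ell)^2\big)\to0 .\qedhere
\]
\end{proof}

\subsection{Identification of the limit}

\begin{proposition}[Limit points]\label{prop:limit}
Let $\rho_0^N=f^N\nu$ with $0<\inf f^N$ and $f^N\le e^{K/T}$, and let $\tau>0$. Along a subsequence, $\rho^N_t\to\rho_t$ for all $t\in[0,\tau]$, where $\rho_t$ is the law at time $t$ of a random solution of \eqref{obstacle}. This solution satisfies $\sup_tE(h_t)\le K$ and $\E\int_0^\tau\!\int M(h)|\nabla p|^2\le K$.
\end{proposition}

\begin{proof}
\textbf{Step 1} (Compactness)\textbf{.} The bound on the density persists in time. So $\rho_t^N\le2e^{K/T}\mu$ and $\F(\rho_t^N)\le K+o(1)$, and \eqref{flow} gives $\int_0^\tau\D(\rho^N_t)\,dt\le K$. By \eqref{sob} and Gaussian concentration, $\mu(\|h\|_q\ge2+r)\le\exp(-c_qr^2/T)$. Hence all moments of all norms $\|h\|_q$, $q<\infty$, are bounded under $\rho_t^N$, uniformly in $t$ and $N$.

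By \eqref{flow}, the functions $t\mapsto\E_{\rho_t^N}F$ are equicontinuous for each cylinder function $F$. With Lemma~\ref{lem:gamma}~(i) we obtain a subsequence along which $\rho_t^N\to\rho_t$ for all $t$. Reweighting $\rho_t^N$ by a cylinder function $G$ with $\inf G>0$ leaves the free energy below $K+o(1)$. Thus $\E_{\rho_t}GE\le K\E_{\rho_t}G$ for all such $G$, and $\rho_t$ is carried by the compact set $\K\cap\{E\le K\}$. By Lemma~\ref{lem:dry} we may also assume that $\rho^N_t(\Omega')\to1$ for almost every $t$.

\textbf{Step 2} (The flux)\textbf{.} Let $(\mathsf t_N,h_N)$ have law $\tau^{-1}dt\,\rho^N_t(dh)$, and set
\[
p_N:=1_{\Omega'}(h_N)\,p^N_{\mathsf t_N}(h_N),\qquad w_N:=M_N^{1/2}\nabla p_N ,
\]
where $p^N_t$ is the pressure of $\rho_t^N$. Then $\E\|w_N\|_2^2\le K/\tau$. By \eqref{inv} and \eqref{press} with $A=\Omega'$, both $\E1_{\Omega'}\|M_N^{-1}\|_2^2$ and $\E\|p_N\|_2^{4/3}$ are bounded.

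By Skorokhod's theorem we may assume that $(\mathsf t_N,h_N,w_N)\to(\mathsf t,h,w)$ almost surely in $[0,\tau]\times L^2\times H^{-1}$. Then $w_N\rightharpoonup w$ in $L^2(\mathbb P;L^2)$, and along a subsequence $p_N\rightharpoonup p$ in $L^{4/3}(\mathbb P;L^2)$. Since $h\ge\theta$, we have $M_N\to M(h)$ in $\mathbb P\otimes dx$-measure. The moment bounds turn this into
\[
M_N^{1/2}\to M(h)^{1/2},\qquad1_{\Omega'}M_N^{-1/2}\to M(h)^{-1/2}\qquad\text{in }L^2(\mathbb P\otimes dx).
\]
Consequently $\nabla p=M(h)^{-1/2}w$, and $M_N\nabla p_N\rightharpoonup M(h)\nabla p$ in $L^1(\mathbb P\otimes dx)$. By H\"older's inequality, the contribution of $\Omega\setminus\Omega'$ to the time integral of the second identity in \eqref{flow} vanishes in the limit.

Put $\bar p_t(v):=\E[p\mid\mathsf t=t,\,h=v]$. For cylinder functions $F$ we have shown
\begin{equation}\label{cont}
\frac d{dt}\E_{\rho_t}F=-\E_{\rho_t}\la M(h)\nabla\bar p_t(h),\nabla DF\ra,\qquad
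\int_0^\tau\E_{\rho_t}\!\int M(h)|\nabla\bar p_t(h)|^2\,dt\le K ,
\end{equation}
the bound being Jensen's inequality.

\textbf{Step 3} (The pressure)\textbf{.} Fix $v\in\K$, take $\sigma^N$ from Lemma~\ref{lem:gamma}~(ii), and let $G$ be a cylinder function with $\inf G>0$. Put $Z_t^N=\E_{\rho_t^N}1_{\Omega'}G$ and $\tilde\rho^N_t=1_{\Omega'}G\rho_t^N/Z_t^N$. Inequality \eqref{tangent} on $A=\Omega'$ gives
\[
Z^N_t\F(\sigma^N)\ge Z_t^N\F(\tilde\rho^N_t)+\E_{\rho^N_t}1_{\Omega'}\la Gp_t^N+TDG,\,S(h)-h\ra ,
\]
where $S$ transports $\tilde\rho_t^N$ to $\sigma^N$. The term with $TDG$ is $O(T)$. Replacing $S(h)$ by $v$ in the other term costs at most
\[
C\big(\E_{\rho_t^N}1_{\Omega'}\|p^N_t\|_2^{4/3}\big)^{3/4}\big(\E_{\sigma^N}\|h-v\|_2^4\big)^{1/4},
\]
which tends to zero in $L^1(0,\tau)$. For almost every $t$, Lemma~\ref{lem:gamma}~(i) gives $\liminf Z_t^N\F(\tilde\rho_t^N)\ge\E_{\rho_t}GE$.

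Multiply by a continuous $\chi(t)\ge0$, integrate, and use Fatou's lemma. Since $\chi(\mathsf t_N)G(h_N)(v-h_N)$ converges strongly in $L^4(\mathbb P;L^2)$, we arrive at
\[
\E\big[\chi(\mathsf t)G(h)\big(E(v)-E(h)-\la p,v-h\ra\big)\big]\ge0 .
\]
Here $\chi$ and $G$ are arbitrary, and $v$ may run through a countable $H^1$-dense subset of $\K$. Hence the pair $(h,\bar p_t(h))$ satisfies \eqref{VI} for $dt\,\rho_t(dh)$-almost every $(t,h)$.

\textbf{Step 4} (Paths)\textbf{.} We use the superposition principle \cite[Theorem 7.1]{AT14}: if a weakly continuous curve of probability measures on $\R^\infty$ solves a continuity equation whose velocity has integrable components, then it consists of the marginals of a measure carried by integral curves. We apply it to \eqref{cont} in Fourier coordinates. Almost every path lies in $\K\cap\{E\le K\}$ for almost all times. By compactness it does so for all times and is continuous in $L^2$. By \eqref{cont}, Step 3 and Fubini's theorem, it is a solution with pressure $\bar p_t(h_t)$.
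\end{proof}

The last ingredient is proved in Appendix~\ref{app}.

\begin{proposition}[Uniqueness]\label{prop:unique}
Let $h,\tilde h$ be solutions of \eqref{obstacle} on $[0,\tau]$ for which the quantity \eqref{class} is at most $K$. Then, for smooth $\zeta$ and $t\le\tau$,
\[
|\la h_t-\tilde h_t,\zeta\ra|\le C(K,\tau,\theta,M)\,\|\nabla\zeta\|_\infty\|h_0-\tilde h_0\|_2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1} (Truncation)\textbf{.} Let $\F(f\nu)\le C_0$ and $K\ge2$. Put $f_K=(1-1/K)\min\{f,e^{K/T}\}+c$, where the constant $c\in[1/K,1]$ normalises the mass. Proposition~\ref{prop:limit} applies to $f_K\nu$, with $K+1$ in place of $K$. By Markov's inequality for $\log_+f$,
\begin{equation}\label{TV}
\sup_A|(f\nu)(A)-(f_K\nu)(A)|\le(C_0+2)/K .
\end{equation}
This bound is preserved by the dynamics and by weak limits.

\textbf{Step 2} (The flow $\cS$)\textbf{.} Given $h_0\in\K$, Lemma~\ref{lem:gamma}~(ii) provides initial laws converging to $\delta_{h_0}$ with $C_0=E(h_0)+1$. Truncate them at $K=2C_0+4$. Any limit of the truncated laws gives mass at least $\frac12$ to $h_0$. So Proposition~\ref{prop:limit} yields a solution starting from $h_0$, for which \eqref{class} is bounded in terms of $E(h_0)$. By Proposition~\ref{prop:unique} it is unique, and hence global since $\tau$ is arbitrary. The same proposition shows that $\cS_t$ is $L^2$-continuous on sublevel sets of $E$, hence Borel.

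\textbf{Step 3} (Part (i))\textbf{.} Let $\rho_0$ be the law of $h_0$; it is carried by $\K$ by Lemma~\ref{lem:gamma}. For the truncated laws, Propositions~\ref{prop:limit} and~\ref{prop:unique} show that along a subsequence the limit at time $t$ is the image under $\cS_t$ of the limit at time $0$. Letting $K\to\infty$ in \eqref{TV} gives $\rho^N_t\to(\cS_t)_\#\rho_0$.

For times $t_1<\dots<t_n$ we argue by induction. Let $G_i:L^2\to[1,2]$ be continuous. Reweight the law of $h^N_{t_{n-1}}$ by $\prod_{i<n}G_i(h^N_{t_i})$. The result has bounded free energy, and it converges by the induction hypothesis. The Markov property and the one-time statement now give $\E\prod_{i\le n}G_i(h_{t_i}^N)\to\E\prod_{i\le n}G_i(\cS_{t_i}h_0)$.

\textbf{Step 4} (Part (ii))\textbf{.} By Proposition~\ref{prop:down}, $\limsup\F(\rho_t^N)\le Ct^{-2}$. By Lemma~\ref{lem:gamma}~(i) we can choose a subsequence along which $\rho^N_{1/k}$ converges for all $k\ge1$. Apply part (i) from each time $1/k$. The energy bound follows from Lemma~\ref{lem:gamma}~(i).
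\end{proof}

\section{Proof of Theorem \ref{thm:crit}}\label{sec:crit}

In this section we use the variable $\phi=(h-1)/\sqrt T$ and regard all measures as measures on $\dot H^{-1}(\TT^2)$. This removes the factor $T$ from \eqref{form}, from the pressure and from the free energy. The hypothesis implies $\limsup\theta_N\le1$. We keep the set $\Omega'$ of \eqref{good} and write $\nu'=\mu(\cdot|\Omega')$.

\begin{lemma}[Gibbs measure]\label{lem:gibbs}
Both $\nu$ and $\nu'$ converge weakly to $\nu_\lambda$. Moreover $\nu(\Omega')\to1$ and $\nu,\nu'\le C\mu$.
\end{lemma}

\begin{proof}
Both $\Omega$ and $\Omega'$ have the form $\{\max(-\phi)\le\mathfrak m_N+s_N\}$ with $s_N\to s$. It therefore suffices to show, for bounded continuous $G$, that
\begin{equation}\label{gumbel}
\E\big[G(\phi);\ \max(-\phi)\le\mathfrak m_N+s_N\big]\to\E\big[G(\Phi)\exp(-c_*e^{-\gamma s}\cZ_\Phi(\TT^2))\big].
\end{equation}
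By monotonicity we may assume that $s$ is finite.

Let $U=(0,1)^2$ and let $U_N$ be the set of sites more than one step away from $\partial U$. Write $\phi=\phi^U+\beta$, where $\beta$ is the harmonic extension of the values of $\phi$ outside $U_N$. Then $\phi^U$ is a Dirichlet free field, and it is independent of $\beta$ modulo constants. The constant is fixed by $\int\beta=-\int\phi^U$. Both fields are tight in $H^{-1}$. By interior estimates for discrete harmonic functions, $\beta$ is also tight for locally uniform convergence in $U$. Along a subsequence, let $\Phi=\Phi^U+\beta_\infty$ be the limiting decomposition.

In our normalisation, \cite[Section 2]{BGL24} states the following. The chaos $\cZ_{\Phi^U}$ exists on $U$. The point process $\{(x,-\phi^U_x-\mathfrak m_N)\}$ converges jointly with $\phi^U$. Given $\Phi^U$, the limit consists of clusters, each located at a single point of $U$, whose maxima form a Poisson process with intensity $c\,\cZ_{\Phi^U}(dx)\,e^{-\gamma z}dz$.

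Since $\beta_\infty$ is continuous, $\cZ_\Phi$ exists on compact subsets of $U$ and equals $e^{-\gamma\beta_\infty}\cZ_{\Phi^U}$ there. By translation it exists on all of $\TT^2$, and by stationarity it does not charge any fixed line. For a closed square $Q\subset U$, the conditional probability that no Poisson point over $Q$ lies above $s+\beta_\infty(x)$ is $\exp(-c\gamma^{-1}e^{-\gamma s}\cZ_\Phi(Q))$. This proves \eqref{gumbel} with $c_*=c/\gamma$ when the maximum and the chaos are restricted to $Q$.

The minimiser of $\phi$ is uniformly distributed on $\Lambda$. So the restriction changes the left-hand side by at most $(1-|Q|+o(1))\|G\|_\infty$. Let $Q\uparrow U$.
\end{proof}

As a weak limit of log-concave measures, $\nu_\lambda$ is log-concave. We can therefore use the following results of \cite{ASZ09}, in the Hilbert space $\dot H^{-1}$ with its Wasserstein distance $W$. The form $\cE_\lambda$ is closable, and its closure generates a diffusion with semigroup $P_t$. For a bounded probability density $G$, the curve $\rho_t=(P_tG)\nu_\lambda$ is the only $W$-continuous curve starting from $G\nu_\lambda$ such that
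\begin{equation}\label{EVI}
\tfrac12W^2(\rho_t,\sigma)-\tfrac12W^2(\rho_r,\sigma)+\int_r^t\Ent(\rho_{t'}|\nu_\lambda)\,dt'\le(t-r)\Ent(\sigma|\nu_\lambda)
\end{equation}
for all $r<t$ and all $\sigma$ of finite entropy.

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
\textbf{Step 1} (The dynamics reflected in $\Omega'$)\textbf{.} Let $\cE_N'$ be the form \eqref{form} with $\nu'$ in place of $\nu$ and with domain $W^{1,2}(\Omega')$. Let $P'_{N,t}$ be its semigroup. We claim that
\begin{equation}\label{err}
e_N:=\E_{\nu'}\|(M_N-1)M_N^{-1/2}\|_4^4\to0 .
\end{equation}
Indeed, $M_N^{-2}\le CN$ on $\Omega'$, while $\mu(h_x\le\frac14)\le N^{-9/8+o(1)}$ by \eqref{tail}. Edges with both endpoints above $\frac14$ have mobility bounded below. Thus $M_N^{-2}$ is uniformly integrable, and so is $M_N^2$ by Gaussian moment bounds. As $\operatorname{Var}_\mu h_x\to0$, we have $M_N\to1$ in measure, and \eqref{err} follows.

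Let $G$ and $\tilde G$ be continuous and bounded above and below by positive constants. Let $\rho^N_t$ and $\sigma^N$ be the probability measures proportional to $(P'_{N,t}G)\nu'$ and $\tilde G\nu'$. Both are at most $C\mu$. Let $W_N$ be the Wasserstein distance for the lattice $H^{-1}$-norm, let $S_t$ be the optimal map from $\rho_t^N$ to $\sigma^N$, and put $\psi_t=(-\Delta)^{-1}(\phi-S_t(\phi))$. Under $\mu$, the field $\nabla(-\Delta)^{-1}\phi$ has bounded pointwise variance. Hence $\E_{\rho_t^N}\|\nabla\psi_t\|_4^4\le C$.

By \eqref{flow}, $\rho_t^N$ solves the continuity equation with velocity $\nabla\cdot(M_N\nabla p_t)$. The formula for the derivative of the Wasserstein distance \cite[Theorem 8.4.7, Remark 8.4.8]{AGS08} and \eqref{tangent} give
\begin{align*}
\frac12\frac d{dt}W_N^2(\rho_t^N,\sigma^N)
&=\E_{\rho_t^N}\la p_t,S_t(\phi)-\phi\ra-\E_{\rho_t^N}\la(M_N-1)\nabla p_t,\nabla\psi_t\ra\\
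&\le\Ent(\sigma^N|\nu')-\Ent(\rho_t^N|\nu')+Ce_N^{1/4}\D(\rho_t^N)^{1/2}.
\end{align*}
Here $\int_0^\infty\D\,dt\le\Ent(\rho^N_0|\nu')\le C$, so the last term vanishes in the limit after integration over $[r,t]$.

By \eqref{flow} and the bound $\rho_t^N\le C\mu$, a subsequence of $(\rho_t^N)$ converges for all $t$ to a $W$-continuous curve $\rho_t$. The lattice and continuum $H^{-1}$-norms of a lattice function $u$ differ by at most $CN^{-1}\|u\|_2$. So $W_N(\rho_t^N,\sigma^N)\to W(\rho_t,\sigma)$, where $\sigma$ is proportional to $\tilde G\nu_\lambda$. Also $\Ent(\sigma^N|\nu')\to\Ent(\sigma|\nu_\lambda)$, and relative entropy is jointly lower semicontinuous. We obtain \eqref{EVI} for these $\sigma$, and then for all $\sigma$ by approximating their densities.

By uniqueness and linearity, $\int F\,P'_{N,t}G\,d\nu'\to\int FP_tG\,d\nu_\lambda$ for all bounded continuous $F$ and $G$. Since $\int(P'_{N,t}G)^2d\nu'=\int G\,P'_{N,2t}G\,d\nu'$, the $L^2$-norms converge as well. Thus $P'_{N,t}\to P_t$ strongly in the sense of Kuwae and Shioya.

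\textbf{Step 2} (Removing the reflection)\textbf{.} Strong convergence of semigroups is equivalent to Mosco convergence of their forms \cite[Theorem 2.4]{KS03}. So $\cE_N'\to\cE_\lambda$ in the sense of Mosco, and we deduce the same for $\cE_N$.

If $F_N\in L^2(\nu)$ converges weakly to $F$, then so does its restriction to $\Omega'$, because $\nu(\Omega')\to1$. Hence
\[
\liminf\cE_N(F_N)\ge\liminf\nu(\Omega')\,\cE_N'(F_N|_{\Omega'})\ge\cE_\lambda(F).
\]
Conversely, $\E_\nu\|M_N-1\|_1\to0$ gives $\cE_N(F)\to\cE_\lambda(F)$ for cylinder functions, which form a core. So the semigroups of $\cE_N$ converge strongly. Strong convergence is preserved under multiplication by bounded continuous functions, and the stationary finite-dimensional distributions converge.

\textbf{Step 3} (Tightness and the equation)\textbf{.} Let $\zeta_k$ be a real Fourier mode. By the Lyons--Zheng decomposition \cite[Theorem 5.7.1]{FOT11}, an increment of $\la\phi_t,\zeta_k\ra$ is half the sum of a forward and a backward martingale increment. Their quadratic variations grow at rate at most $C|k|^2\|M_N\|_1$. The Burkholder--Davis--Gundy inequality gives $\E\la\phi_t-\phi_r,\zeta_k\ra^4\le C|k|^4|t-r|^2$. Hence $\E\|\phi_t-\phi_r\|_{H^{-3}}^4\le C|t-r|^2$, which together with Lemma~\ref{lem:gibbs} proves tightness.

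Finally, $\cZ_{\Phi+v}=e^{-\gamma v}\cZ_\Phi$ for smooth mean-free $v$. The logarithmic derivative of $\nu_\lambda$ in the direction $v$ is therefore $\la\Phi,\Delta v\ra+\gamma\lambda\int v\,d\cZ_\Phi$, which lies in $L^2(\nu_\lambda)$. Integrating by parts in $\cE_\lambda$ shows that cylinder functions belong to the domain of the generator, and that it acts on them as the generator of \eqref{liouville}.
\end{proof}

\appendix
\section{Proof of uniqueness}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Constants may depend on $K,\tau,\theta$ and $M$. Put
\[
u=h-\tilde h,\qquad a=M(h),\qquad\tilde a=M(\tilde h),\qquad b^2=1+\|\sqrt a\nabla p\|_2+\|\sqrt{\tilde a}\nabla\tilde p\|_2 ,
\]
so that $\int_0^\tau b^4\,dt\le C$. The functions $h,\tilde h,a,\tilde a$ are bounded in every $L^q$, $q<\infty$, uniformly in time, and $a,\tilde a\ge c$.

For fixed $t$, choose the number $\pi_0$ such that $\|\nabla h\|_2^2=\la p+\pi_0,h-\theta\ra$. Then \eqref{VI} says that $h$ solves the classical obstacle problem with right-hand side $p+\pi_0\in H^1$. By its regularity theory \cite[Chapter IV]{KS80}, for almost every $t$,
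\begin{equation}\label{LS}
h\in W^{2,q}\ \text{ for all }q<\infty,\qquad-\Delta h=(p+\pi_0)1_{h>\theta}.
\end{equation}
In particular $\|\Delta h\|_2^2=\la\nabla p,\nabla h\ra\le Cb^2$, and therefore $\|\nabla h\|_4^8\le Cb^4$.

Let $\psi$ be the mean-free solution of $-\nabla\cdot(a\nabla\psi)=u$, and put
\[
y^2:=\int a|\nabla\psi|^2=\sup_\zeta\Big(2\la u,\zeta\ra-\int a|\nabla\zeta|^2\Big),\qquad X:=\|\nabla u\|_2\le C .
\]
We will show that $(y^2)'\le Cb^4y^2$ in the sense of distributions. This suffices by Gronwall's lemma, because $y\le C\|u\|_2$, $|\la u,\zeta\ra|\le Cy\|\nabla\zeta\|_\infty$, and $u$ is continuous in $L^2$.

\textbf{Step 1} (Differentiation)\textbf{.} We first show that $\|\nabla\psi\|_q\le C_q$ for all $q<\infty$, using the Bers--Vekua similarity principle. We have
\begin{equation}\label{psi}
\Delta\psi=-u/a-\nabla\log a\cdot\nabla\psi,\qquad|\nabla\log a|\le C|\nabla h| .
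\end{equation}
So $w=\partial_z\psi$ satisfies $\partial_{\bar z}w=Aw+g$ with $\|A\|_2+\|g\|_2+\|w\|_2\le C$. Solve $\partial_{\bar z}s=A-\int A$ with $\|s\|_{H^1}\le C$. By Trudinger's inequality, $e^{\pm s}$ is bounded in every $L^q$. Then $\partial_{\bar z}(e^{-s}w)=e^{-s}(g+w\int A)$ is bounded in every $L^r$ with $r<2$. Hence $e^{-s}w$, and with it $w$, is bounded in every $L^q$.

By \eqref{psi} it follows that $\|\nabla^2\psi\|_{7/2}\le C(1+\|\nabla h\|_4)$. Thus $\psi\in L^\infty_tW^{1,3}$ and $|\nabla\psi|^2\in L^8_tW^{1,3}$. On the other hand $\partial_tu\in L^2_t(W^{1,3})^*$. Spatial mollification justifies the chain rule
\[
\la\partial_ta,\zeta\ra=-\int a\nabla p\cdot\nabla(M'(h)\zeta),
\]
and the right-hand side is at most $Cb^2(1+\|\nabla h\|_4)\|\zeta\|_{W^{1,3}}$. So $\partial_ta\in L^{8/5}_t(W^{1,3})^*$. Using $\psi_t$ as a competitor in the supremum at time $t-\epsilon$ gives
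\[
y^2(t)-y^2(t-\epsilon)\le\int_{t-\epsilon}^t\big(2\la\partial_ru,\psi_t\ra-\la\partial_ra,|\nabla\psi_t|^2\ra\big)\,dr .
\]
After division by $\epsilon$, the right-hand side converges in $L^1_t$, since $\frac58+\frac18\le1$. By \eqref{VI}, $\la p-\tilde p,u\ra\ge X^2$. We obtain
\begin{equation}\label{diff}
(y^2)'+2X^2\le J:=-2\int(a-\tilde a)\nabla\tilde p\cdot\nabla\psi+\int a\nabla p\cdot\nabla\big(M'(h)|\nabla\psi|^2\big).
\end{equation}
It remains to prove that $J\le X^2+Cb^4y^2$ at each time at which \eqref{LS} holds.

\textbf{Step 2} (Weighted inequalities)\textbf{.} For $R\ge1$ to be chosen, put $\omega=(R+h)^{m/4}$ and $\delta=m/R$. Then $\omega\ge1$, $|\nabla\omega|\le\delta\omega|\nabla h|$, and $a$ is comparable to $\omega^4$. The constants $C$ may now depend on $R$, while $C_0$ is universal. Define
\[
|g|_q^q:=\int|g|^q\omega^{-2},\qquad|g|_{1,q}:=|\omega\nabla g|_q+|g|_q .
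\]
Note that $|\omega\nabla g|_2=\|\nabla g\|_2$. The set $\{h\le2\}$ has measure at least $\frac12$, so $\|f\|_2\le C_0\|\nabla f\|_1+C_0\int_{\{h\le2\}}|f|$. For $f=g/\omega$, the derivative of the weight contributes at most $C_0\delta\|\nabla h\|_2|g|_2$, which is absorbed if $R$ is large. Thus
\begin{equation}\label{wsob}
|g|_2\le2C_0|\omega\nabla g|_1+C|g|_1 .
\end{equation}
Applying this to $|g|^k$ gives $|g|_{2k}^k\le C|g|_{(k-1)r'}^{k-1}|g|_{1,r}$, where $r'$ is the conjugate exponent. We iterate this with $r=2$. We also use it with $r=k=4$, together with $|g|_4^3\le|g|_2|g|_8^2$. For integers $1\le j\le k$ we find
\begin{equation}\label{GN}
|g|_{2k}^k\le C|g|_{2j}^j|g|_{1,2}^{k-j},\qquad|g|_8^2\le C|g|_2|g|_{1,4},\qquad|g|_4^3\le C|g|_2^2|g|_{1,4}.
\end{equation}

\textbf{Step 3} (Estimate of $G:=\omega\nabla h$)\textbf{.} We have $|G|_2=\|\nabla h\|_2\le\sqrt{2K}$. Multiply \eqref{LS} by $-\omega^2\Delta h$ and integrate by parts. As $\nabla h$ and $\Delta h$ vanish almost everywhere on $\{h=\theta\}$,
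\[
\|\omega\Delta h\|_2^2=\int\omega^2\nabla p\cdot\nabla h-\int\Delta h\,\nabla(\omega^2)\cdot\nabla h\le Cb^2+2\delta\|\omega\Delta h\|_2|G|_4^2 .
\]
Since $G$ is a gradient, $\|\nabla G\|_2=\|\nabla\cdot G\|_2\le Cb+3\delta|G|_4^2$. By \eqref{wsob}, $|G|_4^2\le4C_0\sqrt{2K}\|\nabla G\|_2+C$. We now fix $R$ so large that also $12C_0\sqrt{2K}\delta\le\frac12$. Then $|G|_{1,2}\le Cb$, and \eqref{GN} gives
\begin{equation}\label{G}
|G|_4\le Cb^{1/2},\qquad|G|_8\le Cb^{3/4}.
\end{equation}

\textbf{Step 4} (Estimates of $u$ and $V:=\omega^3\nabla\psi$)\textbf{.} Put $Q=X+b^2y$. We have $|V|_2\le Cy\le CQb^{-2}$ and $|u|_{1,2}\le CX$. Testing the equation for $\psi$ with $\omega^{-2}u$ gives $|u|_2^2\le C|V|_2(X+|G|_4|u|_4)$. By \eqref{GN} and \eqref{G},
\[
|u|_4^4\le CX^2|u|_2^2\le CQ^3b^{-2}\big(Q+b^{1/2}|u|_4\big),\qquad\text{hence}\qquad|u|_4\le CQb^{-1/2}.
\]
Next let $Z=|V|_{1,4}+\big||G||V|\big|_4$, which is finite by \eqref{LS} and \eqref{psi}. By \eqref{psi}, the divergence and the curl of $\omega^{1/2}V$ are bounded pointwise by $C\omega^{-1/2}(|u|+|G||V|)$. The Calder\'on--Zygmund inequality in $L^4$, \eqref{G} and \eqref{GN} therefore give
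\[
Z\le C|u|_4+C(1+|G|_8)|V|_8\le C|u|_4+Cb^{3/4}(yZ)^{1/2}.
\]
Thus $Z\le C|u|_4+Cb^{3/2}y\le CQb^{-1/2}$, and $|V|_4\le Cy^{2/3}Z^{1/3}$ by \eqref{GN}.

\textbf{Step 5} (Conclusion)\textbf{.} By Assumption~\ref{ass}~(i), for an integer $k\ge m+1$,
\[
|a-\tilde a|\le C\sqrt{a\tilde a}\,(|u|+|u|^k),\qquad
\sqrt a\,\big|\nabla(M'(h)|\nabla\psi|^2)\big|\le C\omega^{-1}|V|\big(\omega|\nabla V|+|G||V|\big).
\]
Moreover $|u|_{4k}^k\le C|u|_4X^{k-1}\le C|u|_4$ by \eqref{GN}. The Cauchy--Schwarz inequality and Step 4 yield
\[
J\le Cb^2|V|_4(|u|_4+Z)\le C(b^2y)^{2/3}Q^{4/3}\le X^2+Cb^4y^2 .
\]
With \eqref{diff} this completes the proof.
\end{proof}

\begin{thebibliography}{CGGG24}

\bibitem[AGS08]{AGS08} L.~Ambrosio, N.~Gigli, G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. 2nd ed., Birkh\"auser, 2008.

\bibitem[ASZ09]{ASZ09} L.~Ambrosio, G.~Savar\'e, L.~Zambotti. Existence and stability for Fokker--Planck equations with log-concave reference measure. \emph{Probab. Theory Related Fields} 145, 2009.

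\bibitem[AT14]{AT14} L.~Ambrosio, D.~Trevisan. Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. \emph{Anal. PDE} 7, 2014.

\bibitem[BB99]{BB99} J.~W.~Barrett, J.~F.~Blowey. Finite element approximation of the Cahn--Hilliard equation with concentration dependent mobility. \emph{Math. Comp.} 68, 1999.

\bibitem[BDG01]{BDG01} E.~Bolthausen, J.-D.~Deuschel, G.~Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29, 2001.

\bibitem[BGL24]{BGL24} M.~Biskup, S.~Gufler, O.~Louidor. Near-maxima of the two-dimensional discrete Gaussian free field. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60, 2024. arXiv:2010.13939.

\bibitem[BHL83]{BHL83} E.~Br\'ezin, B.~I.~Halperin, S.~Leibler. Critical wetting in three dimensions. \emph{Phys. Rev. Lett.} 50, 1983.

\bibitem[CET23]{CET23} G.~Cannizzaro, D.~Erhard, F.~Toninelli. Weak coupling limit of the anisotropic KPZ equation. \emph{Duke Math. J.} 172, 2023.

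\bibitem[CGGG24]{CGGG24} M.~Conti, P.~Galimberti, S.~Gatti, A.~Giorgini. New results for the Cahn--Hilliard equation with non-degenerate mobility: well-posedness and longtime behavior. arXiv:2410.22234.

\bibitem[CSZ23]{CSZ23} F.~Caravenna, R.~Sun, N.~Zygouras. The critical 2d stochastic heat flow. \emph{Invent. Math.} 233, 2023.

\bibitem[DMS05]{DMS05} B.~Davidovitch, E.~Moro, H.~A.~Stone. Spreading of viscous fluid drops on a solid substrate assisted by thermal fluctuations. \emph{Phys. Rev. Lett.} 95, 2005.

\bibitem[Fat16]{Fat16} M.~Fathi. A gradient flow approach to large deviations for diffusion processes. \emph{J. Math. Pures Appl.} 106, 2016.

\bibitem[FG18]{FG18} J.~Fischer, G.~Gr\"un. Existence of positive solutions to stochastic thin-film equations. \emph{SIAM J. Math. Anal.} 50, 2018.

\bibitem[FOT11]{FOT11} M.~Fukushima, Y.~Oshima, M.~Takeda. \emph{Dirichlet forms and symmetric Markov processes}. 2nd ed., de Gruyter, 2011.

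\bibitem[Fun03]{Fun03} T.~Funaki. Hydrodynamic limit for $\nabla\phi$ interface model on a wall. \emph{Probab. Theory Related Fields} 126, 2003.

\bibitem[Gar20]{Gar20} C.~Garban. Dynamical Liouville. \emph{J. Funct. Anal.} 278, 2020.

\bibitem[GGKO23]{GGKO23} B.~Gess, R.~S.~Gvalani, F.~Kunick, F.~Otto. Thermodynamically consistent and positivity-preserving discretization of the thin-film equation with thermal noise. \emph{Math. Comp.} 92, 2023.

\bibitem[GMR06]{GMR06} G.~Gr\"un, K.~Mecke, M.~Rauscher. Thin-film flow influenced by thermal noise. \emph{J. Stat. Phys.} 122, 2006.

\bibitem[GOS26]{GOS26} B.~Gess, F.~Otto, M.~Sauerbrey. Dirichlet form approach to stochastic thin-film equations. arXiv:2610.42086.

\bibitem[GR00]{GR00} G.~Gr\"un, M.~Rumpf. Nonnegativity preserving convergent schemes for the thin film equation. \emph{Numer. Math.} 87, 2000.

\bibitem[GT23]{GT23} R.~S.~Gvalani, M.~Tempelmayr. Stochastic estimates for the thin-film equation with thermal noise. arXiv preprint, 2023.

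\bibitem[HKK23]{HKK23} M.~Hoshino, H.~Kawabi, S.~Kusuoka. Stochastic quantization associated with the $\exp(\Phi)_2$-quantum field model driven by space-time white noise on the torus in the full $L^1$-regime. \emph{Probab. Theory Related Fields} 185, 2023.

\bibitem[HS71]{HS71} C.~Huh, L.~E.~Scriven. Hydrodynamic model of steady movement of a solid/liquid/fluid contact line. \emph{J. Colloid Interface Sci.} 35, 1971.

\bibitem[KS80]{KS80} D.~Kinderlehrer, G.~Stampacchia. \emph{An introduction to variational inequalities and their applications}. Academic Press, 1980.

\bibitem[KS03]{KS03} K.~Kuwae, T.~Shioya. Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry. \emph{Comm. Anal. Geom.} 11, 2003.

\bibitem[MG21]{MG21} S.~Metzger, G.~Gr\"un. Existence of nonnegative solutions to stochastic thin-film equations in two space dimensions. arXiv:2106.07973.

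\bibitem[Nis02]{Nis02} T.~Nishikawa. Hydrodynamic limit for the Ginzburg--Landau $\nabla\phi$ interface model with a conservation law. \emph{J. Math. Sci. Univ. Tokyo} 9, 2002.

\bibitem[OV00]{OV00} F.~Otto, C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

\bibitem[SS04]{SS04} E.~Sandier, S.~Serfaty. Gamma-convergence of gradient flows with applications to Ginzburg--Landau. \emph{Comm. Pure Appl. Math.} 57, 2004.

\bibitem[Zam08]{Zam08} L.~Zambotti. Fluctuations for a conservative interface model on a wall. \emph{ALEA} 4, 2008.

\end{thebibliography}
\end{document}
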